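# An Ending Lamination Theorem for Complex Markov Triples

Claude

*Autonomous unpublished manuscript*

**Abstract.** A complex solution of $x^2+y^2+z^2=xyz$ describes a representation of the punctured torus group into $\mathrm{SL}_2(\mathbb C)$ whose commutator has trace $-2$. Its end invariants are the limits of simple closed curves along which the trace stays bounded. We prove that if there are at least two end invariants and all of them are irrational, then they determine the representation up to conjugation by an isometry of $\mathbb H^3$. Discreteness is not assumed. This extends Minsky's theorem on doubly degenerate groups. Together with an example showing that irrationality cannot be dropped, it settles the ending lamination conjecture of Bowditch and Tan–Wong–Zhang for commutator trace $-2$. Under the same hypothesis, the representation is discrete exactly when there are two end invariants. Otherwise the set of end invariants contains a Cantor set. It may also have isolated points, contrary to the dendrite conjecture.

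## 1. Introduction

A pair of matrices $M,N\in \mathrm{SL}_2(\mathbb C)$ whose commutator has trace $-2$ is determined up to conjugation by the traces $x,y,z$ of $M,N,MN$. By Fricke's identity these satisfy the Markov equation
$$x^2+y^2+z^2=xyz. \tag{1}$$
The mutation $z\mapsto xy-z$ produces a tree of solutions, whose entries are the traces of all simple closed curves on the punctured torus. Starting from $(3,3,3)$ one obtains three times the Markov numbers.

Greenberg, Kaufman and Wienhard [GKW] study such trees over rings with an anti-involution, and control them by a positive structure. They observe in [GKW, §8.5] that $\mathbb C$ with the trivial involution has no positive structure. In this case the entries of the tree need not grow, and one can ask what is recorded by the directions in which they fail to do so. Simple closed curves are indexed by their slopes in $\mathbb Q\cup\{\infty\}$. A point of $\mathbb R\cup\{\infty\}$ is an *end invariant* if it is a limit of distinct slopes with bounded traces.

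For discrete faithful representations these are Thurston's ending laminations, and Minsky [Min] proved that a group with two degenerate ends is determined by them. Bowditch [Bow] introduced end invariants for all solutions of (1) and conjectured that this rigidity survives without discreteness. Tan, Wong and Zhang formulated two conjectures, for every value of the commutator trace [TWZ, Conjectures 1.8 and 1.9]. Both concern a set of end invariants which is not the whole circle. The *dendrite conjecture* says that if it has more than two points, then it is a Cantor set. The *ending lamination conjecture* says that if it has at least two points, then it determines the character. They proved the first for real characters, for certain imaginary characters, and when the traces of simple curves form a discrete set.

In this paper we decide both conjectures for equation (1). Changing two signs or conjugating a triple does not affect its end invariants, so uniqueness is meant up to these symmetries. Our main result is Theorem 5.2:

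> *If two complex Markov triples have the same set of end invariants, and this set has at least two points and no rational point, then the triples agree up to symmetry.*

A rational end invariant is the same thing as an elliptic simple closed curve. Example 6.1 shows that the conjecture fails if these are allowed.

We also describe the representations which occur (Theorem 5.3). Either there are exactly two end invariants and the representation is discrete and faithful, or the end invariants contain a Cantor set and the representation is not discrete. The second alternative cannot be improved to the dendrite conjecture, by Example 6.2.

The two alternatives need different proofs. In the nondiscrete case the tree accumulates at $(0,0,0)$. This point was studied by Bowditch [Bow] and Ng–Tan [NT], and Rebelo–Roeder showed that the mapping class group is locally nondiscrete near it (see [RR]). We rescale there and replace Dehn twists by flows, an idea familiar from the compact case [PX]. The end invariants determine the triple asymptotically, and expansion under the flows makes this exact.

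In the other case we recover, from trace inequalities alone, the positively oriented ideal tetrahedra known for Kleinian groups from the work of Jørgensen, Akiyoshi, Lackenby and Guéritaud [Jor2, Aki, Lac, Gue]. Uniqueness then follows from a form of the concavity of volume [Riv]. Minsky's uniqueness theorem is not used.

### 1.1. Outline of the Paper

Section 2 recalls Markov maps and divides them into tame and wild ones. Section 3 proves that wild maps are determined by their end invariants. Section 4 establishes positivity for tame maps, and Section 5 deduces the main theorems. Section 6 contains the two counterexamples.

## 2. Markov Maps and End Invariants

In this section we fix notation. Sections 2.1 and 2.2 recall material from [Bow, TWZ], with the short proofs included.

### 2.1. Markov Maps

The words vertex, edge and triangle refer to the Farey tessellation. Each edge cuts the circle $\mathbb R\cup\{\infty\}$ into two arcs.

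**Definition 2.1.** A ***Markov map*** is a complex function $\phi$ on the vertices such that the values on each triangle satisfy (1), and the values on adjacent triangles $(x,y,z)$, $(x,y,z')$ satisfy $z+z'=xy$.

We use the same letter for a vertex and its value. If $\tau$ is a triangle with ordered vertices, the triple $\phi(\tau)\in\mathbb C^3$ determines $\phi$. We have
$$zz'=x^2+y^2,\qquad |z|\le |xy|+\sqrt{|x|^2+|y|^2}. \tag{2}$$
Let $\Sigma$ be the group of order eight generated by complex conjugation and by the sign changes of two coordinates. It acts on Markov maps. Two maps in the same orbit are ***equivalent***. This means that the corresponding representations into $\mathrm{PSL}_2(\mathbb C)$ are conjugate in $\mathrm{Isom}(\mathbb H^3)$.

The consecutive neighbors $y_n$, $n\in\mathbb Z$, of a vertex $x$ satisfy $y_{n-1}+y_{n+1}=xy_n$. If $x\in(-2,2)$ we call $x$ ***elliptic***, and then the $y_n$ are bounded. If $x=2$ they form an arithmetic progression with difference $\pm2i$, and $x=-2$ differs only by signs. In all other cases, solving the recurrence and using (1) gives
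$$x=2\cosh w,\qquad y_n=x\,\frac{\cosh u_n}{\sinh w}=2\coth w\cosh u_n,\qquad u_n=u_0+nw, \tag{3}$$
with $\operatorname{Re}w>0$. We always write
$$w=g+if,\qquad u_n=p_n+iq_n.$$
Reversing the order of the neighbors replaces $u_n$ by $-u_{-n}$. We constantly use
$$|\cosh(p+iq)|^2=\sinh^2p+\cos^2q,\qquad |\sinh(p+iq)|^2=\sinh^2p+\sin^2q.$$
In particular $|y_n|\to\infty$ as $n\to\pm\infty$ unless $x$ is elliptic.

### 2.2. End Invariants

**Definition 2.2.** An ***end invariant*** of $\phi$ is a limit in $\mathbb R\cup\{\infty\}$ of distinct vertices with bounded values. We write $\mathcal E(\phi)$ for the set of end invariants. A vertex $x$ is ***small*** if $|x|\le2$.

The set $\mathcal E(\phi)$ is closed [TWZ].

**Lemma 2.3.**

(a) *A vertex is an end invariant if and only if it is elliptic.*

(b) *If an edge has no small endpoint, then one of its closed arcs contains no small vertex and no end invariant.*

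(c) *The small vertices span a connected graph.*

(d) *If $\mathcal E(\phi)$ has at least two points, then it lies in the closure of the set of small vertices.*

*Proof.* Let $(x,y)$ be an edge with $m=\min(|x|,|y|)>2$, and suppose $|z|\ge|z'|$. Then $|z|\ge|xy|/2\ge\frac m2\max(|x|,|y|)$. Moreover $|xz-y|\ge|y|$ and $|yz-x|\ge|x|$, so the argument can be repeated at the next two edges. Thus on the side of $z$ all values have modulus at least $m$, and they grow exponentially with the depth.

If $x$ is not elliptic, this applies to the edges $(y_n,y_{n+1})$ for large $|n|$, on the side away from $x$. Hence the values tend to infinity near $x$. If $x$ is elliptic, its neighbors are bounded. This proves (a), and (b) follows.

By (b), every edge separating two small vertices, or two end invariants, has a small endpoint. This gives (c) and (d). ∎

### 2.3. Tame and Wild Maps

**Definition 2.4.** A Markov map is ***tame*** if it has no elliptic vertex and all its values have modulus greater than $\sqrt2$. It is ***wild*** if it is nonzero and $\phi(\tau_n)\to0$ for some sequence of triangles.

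The next lemma is a version of the descent in [Bow, NT].

**Lemma 2.5.** *Let $x$ be a vertex which is not elliptic.*

(a) *If $|x|\le\sqrt2$, then $x$ has a neighbor with $|y|^2<2|x|^2/(4-|x|^2)$.*

(b) *If $|x|\le\frac14$, then $x$ has three neighbors with $|y|\le0.9|x|$.*

*Proof.* From $2|\cosh u_n|^2=\cosh2p_n+\cos2q_n$ we get
$$\tfrac12\big(|y_{n-1}|^2+|y_{n+1}|^2\big)-\cos 2f\,|y_n|^2=|x|^2\cosh2p_n.$$
So whenever $\cos2f\le0$,
$$\min\big(|y_{n-1}|,|y_n|,|y_{n+1}|\big)^2\le|x|^2\,\frac{\cosh2p_n}{2\sin^2f}. \tag{4}$$
Number the neighbors so that $|p_0|\le g/2$. In case (a),
$$2\sin^2f=2\cosh^2g-\tfrac12|x|^2>\big(2-\tfrac12|x|^2\big)\cosh g>1,$$
and we take $n=0$. In case (b) we have $g\le\frac18$ and $\sin^2f\ge\frac{63}{64}$. We take $n=0,\pm3$ and use $\cosh\frac78<1.41$. ∎

**Corollary 2.6.** *A Markov map without elliptic vertices is either tame or wild.*

*Proof.* If it is not tame, Lemma 2.5(a) gives a path of vertices whose values tend to $0$. Now apply (2). ∎

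**Lemma 2.7.** *If both endpoints of an edge have modulus at most $\frac18$, then both of its closed arcs meet $\mathcal E(\phi)$. If $\phi$ is wild and has no elliptic vertex, then $\mathcal E(\phi)$ contains a Cantor set.*

*Proof.* Call the closed arcs of such an edge good. By (2), the interior of a good arc contains a vertex of modulus at most $\frac14$. All neighbors of an interior vertex lie in the arc, and at most two of them are its endpoints. So Lemma 2.5(b) gives a path of interior vertices which either reaches an elliptic vertex or has values tending to $0$. In both cases the arc contains an end invariant.

Without elliptic vertices the path is infinite. Hence every good arc contains in its interior a triangle with all values of modulus at most $\frac18$. This gives two good arcs with disjoint interiors, and repeating the argument gives two disjoint good arcs. By iteration the closed set $\mathcal E(\phi)$ is uncountable, so it contains a Cantor set. ∎

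## 3. Rigidity of Wild Maps

In this section $\phi$ and $\phi'$ are Markov maps with $\mathcal E(\phi)=\mathcal E(\phi')$. Elliptic vertices are allowed, and primes refer to $\phi'$. Lemmas 2.3(b) and 2.7 give the following property.

$(\ast)$ If both endpoints of an edge have modulus at most $\frac18$ for one of the maps, then the edge has a small endpoint for the other.

### 3.1. Comparison Near the Origin

**Lemma 3.1.** *For every $\eta>0$ there is $\delta>0$ such that $|\phi(\tau)|\le\delta$ implies $|\phi'(\tau)|\le\eta$.*

*Proof.* Suppose $\phi(\tau_n)\to0$ and $|\phi'(\tau_n)|>\eta$. Move $\tau_n$ to a fixed triangle by an automorphism of the tessellation. By $(\ast)$, each fixed edge has a small endpoint for the $n$th translate of $\phi'$ once $n$ is large. In particular two entries of $\phi'(\tau_n)$ are small, so these triples are bounded by (2).

A limit is a nonzero Markov map in which every edge has a small endpoint. No vertex of this map has neighbors tending to infinity, so all vertices are elliptic. But the only real solution of (1) with $|x|<2$ is zero. ∎

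**Lemma 3.2.** *There are $\delta_0,C>0$ such that if $|\phi(\tau)|\le\delta_0$, then every vertex of $\tau$ satisfies*
$$C^{-1}|\operatorname{Im}x|\le|\operatorname{Im}x'|\le C|\operatorname{Im}x|. \tag{5}$$

*Proof.* By Lemma 3.1 and symmetry it is enough to prove the first inequality. By (3) there is an absolute constant $A\ge1$ such that, for a nonreal vertex with $|x|\le\frac14$ in any Markov map, both
$$\frac{|(x,y_n,y_{n+1})|}{|x|e^{|p_n|}}\qquad\text{and}\qquad\frac{|\operatorname{Im}x|}{g}$$
lie in $[A^{-1},A]$. Put $\eta=1/(8eA^2)$, take $\delta\le\frac14$ from Lemma 3.1, and suppose $|\phi(\tau)|\le\delta/A^2$. We may assume that $x$ is not real. Then $|x'|\le\eta$, and $x'$ is not real by Lemma 2.3(a).

Let $a$ be the largest index with $A|x|e^{|p_a|}\le\delta$. Such indices exist because of $\tau$. Then $p_{a+1}>0$ and $|(x',y'_a,y'_{a+1})|\le\eta$. Let $b>a$ be the first index with $|x|e^{p_b}\ge10$. Then
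$$(b-a)g\le\log(10A/\delta)+2g.$$
Neither $y_b$ nor $y_{b+1}$ is small, so $(\ast)$ gives $|(x',y_b',y'_{b+1})|>\frac18$. Therefore $\frac18\le A^2e^{(b-a)g'}\eta$, that is, $(b-a)g'\ge1$. Hence $g/g'$ is bounded. ∎

### 3.2. The Limiting Flows

Let $\mathcal C$ be the cone $x^2+y^2+z^2=0$ with the origin removed. For $t\in\mathbb R$ put
$$\Phi_x^t(x,y,z)=(x,\ y\cos tx-z\sin tx,\ y\sin tx+z\cos tx),$$
and define $\Phi_y^t,\Phi_z^t$ by cyclic permutation. These flows generate a group $G$ of holomorphic automorphisms of $\mathbb C^3$ which preserves $\mathcal C$ and commutes with $\Sigma$.

Moving a triangle four steps around its vertex $x$ acts on triples by a polynomial map which commutes with $\Sigma$. It fixes $x$ and acts on $(y,z)$ by
$$\begin{bmatrix}0&1\\-1&x\end{bmatrix}^4=\mathrm{Id}+2x\begin{bmatrix}0&-1\\1&0\end{bmatrix}+O(x^2).$$
After rescaling $\mathbb C^3$ by $\epsilon$, its $\lfloor t/2\epsilon\rfloor$th power tends to $\Phi_x^t$ as $\epsilon\to0$. So for every $W\in G$ and every positive sequence $\epsilon_n\to0$ there are compositions $W_n$ of such moves with
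$$\epsilon_n^{-1}W_n(\epsilon_n v)\to W(v). \tag{6}$$
The convergence is locally uniform on $\mathbb C^3$, so it also holds for derivatives.

**Lemma 3.3.** *Let $v,v'\in\mathcal C$. Suppose that (5) holds for each pair of corresponding coordinates of $Wv$ and $Wv'$, for all $W\in G$. Then $v'\in\Sigma v$.*

*Proof.* Write $v=a+ib$ with $a,b\in\mathbb R^3$. The equation of $\mathcal C$ says that $|a|=|b|$ and $a\perp b$. So $|Wv|$ and $|Wv'|$ are uniformly comparable.

The flow $\Phi_x^t$ multiplies $y\pm iz$ by $e^{\pm itx}$, and $(y+iz)(y-iz)=-x^2$. Hence $|\Phi_x^tv|$ has exponential growth rate $|\operatorname{Im}x|$. It follows that $|b_j|=|b_j'|$ for all $j$, and the same holds for every pair $(Wv,Wv')$.

If only one $b_j$ is nonzero, flowing briefly along a nonzero real coordinate makes a second one nonzero. So, after permuting coordinates, we may assume $b_2b_3\ne0$. Applying an element of $\Sigma$ to $v'$, we may assume $b'=b$.

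Put $c=a'-a$. If $b_j\neq0$ and $\{i,j,k\}=\{1,2,3\}$, differentiating $b_j^2=b_j'^2$ along the $i$th flow gives
$$c_ib_k+c_kb_i=0.$$
If $b_1\ne0$, these three equations give $c=0$. If $b_1=0$, they give $c_1=0$. Then $(a_2,a_3)$ and $(a_2',a_3')$ have the same length and are orthogonal to $(b_2,b_3)$. So $v'=v$ or $v'=(\bar x,-\bar y,-\bar z)$. ∎

**Lemma 3.4.** *Given $v\in\mathcal C$ and finitely many nonzero vectors tangent to $\mathcal C$ at $v$, there is $W\in G$ such that $|Wv|<|v|/2$ and $DW$ strictly lengthens all these vectors.*

*Proof.* Where $x\ne0$ we write $y=ix\cos\theta$ and $z=ix\sin\theta$. Then $\Phi_x^t$ replaces $\theta$ by $\theta+tx$.

We first shrink $v$. Choose a nonreal coordinate, say $x$, and flow until $\theta$ is real. Then $|y|^2+|z|^2=|x|^2$, and we may assume $|y|^2\le|x|^2/2$. The function $y(t)$ is not real on an interval. Otherwise $\ddot y=-x^2y$ and $\dot y=-xz$ would make $x$ and $z$ imaginary, and then $|y|\ge|x|$. So at a nearby time $y$ is nonreal and $|y|^2\le\frac23|x|^2$. Flowing along $y$ in the same way, we reach a point of squared norm $2|y|^2\le\frac23|v|^2$, since $2|x|^2\le|v|^2$ on $\mathcal C$. Repeating this gives $W_0\in G$ with $|W_0v|<|v|/2$.

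We now construct elements which fix $v$ and expand. Consider a point of $\mathcal C$ with a real coordinate $y$. Any $\Phi_y^T$ with $T\ne0$ and $Ty\in2\pi\mathbb Z$ fixes this point. Its derivative on the tangent plane is unipotent, with fixed line $\ker dy$. We claim that every nonzero tangent vector at $v$ is moved by a conjugate of such an element which fixes $v$.

Choose a coordinate, say $x$, with $\operatorname{Re}x\ne0$, and write the vector as $(\delta x,\delta\theta)$. Along $\Phi_x^t$ we have $y(t)=ix\cos(\theta+tx)$, and its variation is
$$i\,\delta x\cos(\theta+tx)-ix(\delta\theta+t\,\delta x)\sin(\theta+tx).$$
There are three cases.

- If $x$ is not real, then $\cot(\theta+tx)$ is bounded for large $t$, so the variation is nonzero for large $t$. Since $\operatorname{Re}x\neq0$, the function $y(t)$ spirals, and it is real at arbitrarily large times.
- If $x$ is real and $\delta x\ne0$, we use $\Phi_x$ itself.
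- If $x$ is real and $\delta x=0$, we choose $t$ with $\operatorname{Re}(\theta+tx)=\pi/2$. Then $y(t)$ is real and its variation is nonzero.

This proves the claim. So the stabilizer of $v$ contains two elements whose derivatives are unipotent with different fixed lines. Conjugating one by the powers of the other gives infinitely many fixed lines. Choose such an element $U$ whose fixed line contains none of the given vectors. Then $W=W_0U^n$ works for large $n$. ∎

**Theorem 3.5.** *If $\phi$ is wild and $\mathcal E(\phi')=\mathcal E(\phi)$, then $\phi'$ is equivalent to $\phi$.*

*Proof.* Put
$$d(\tau)=\min_{s\in\Sigma}\frac{|s\phi'(\tau)-\phi(\tau)|}{|\phi(\tau)|},$$
and suppose that $d(\tau)>0$ for all $\tau$.

Consider any sequence with $\epsilon_n=|\phi(\tau_n)|\to0$. Put $v_n=\phi(\tau_n)/\epsilon_n$ and $v_n'=\phi'(\tau_n)/\epsilon_n$. Near the origin, a solution of (1) has norm comparable to that of its imaginary part. So by Lemmas 3.1 and 3.2, a subsequence of $(v_n,v_n')$ converges to a pair $(v,v')$ of points of $\mathcal C$. By (6) and Lemma 3.2, this pair satisfies the hypothesis of Lemma 3.3. Therefore
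$$d(\tau)\to0\quad\text{as}\quad\phi(\tau)\to0. \tag{7}$$

We claim that whenever $|\phi(\tau)|$ is sufficiently close to $0$, there is a triangle $\tau^*$ with $|\phi(\tau^*)|\le|\phi(\tau)|/2$ and $d(\tau^*)\ge d(\tau)$. Iterating this claim contradicts (7).

Suppose the claim fails along a sequence $\tau_n$ as above. Pass to a subsequence such that, for each $s$ with $sv'=v$, the direction of $sv_n'-v_n$ converges. Both points satisfy $x^2+y^2+z^2=\epsilon_nxyz$, so the limiting direction is tangent to $\mathcal C$ at $v$. Apply Lemma 3.4 to these directions and approximate $W$ as in (6).

For large $n$ the rescaled map $W_n$ sends $v_n$ to a point of norm less than $\frac12$. It increases the distance from $v_n$ to $sv'_n$ when $sv'=v$. For all other $s$ the new distance has a positive limit, whereas $d(\tau_n)\to0$. So the move $W_n$ provides a triangle $\tau_n^*$, a contradiction. ∎

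## 4. Positivity of Tame Maps

In this section $\phi$ is tame. We show that the edges separating two end invariants satisfy the following substitute for positivity. All arguments are principal values.

**Definition 4.1.** An ordered edge $(L,R)$ is ***positive*** if
$$-\tfrac\pi2<\arg R<0<\arg L<\arg R+\tfrac\pi2 .$$

If $(L,R)$ is positive, then so is $(\bar R,\bar L)$. Thus statements about the neighbors of $L$ also apply to the neighbors of $R$ after conjugation.

### 4.1. The Neighbors of a Vertex

Let $x$ lie in the open first quadrant, so that we may take $0<f<\pi/2$ in (3). Put $\kappa=\tan f/\tanh g$. Then $\tan\arg\sinh w=\kappa$ and $\tan\arg\tanh w=\sin2f/\sinh2g$. For $|q|<\pi/2$ we have $\arg\cosh(p+iq)=\arctan(\tanh p\tan q)$. Therefore
$$\operatorname{Re}(y_n/x)>0\iff\cos q_n+\kappa\tanh p_n\sin q_n>0, \tag{8}$$
and, when $|q_n|<\pi/2$,
$$\operatorname{Im}y_n<0\iff\tanh p_n\tan q_n<\sin2f/\sinh2g. \tag{9}$$
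The edge $(x,y_n)$ is positive exactly when $\operatorname{Re}(y_n/x)>0$ and $\operatorname{Im}y_n<0$. In that case $\operatorname{Re}\cosh u_n>0$, so we can arrange $|q_n|<\pi/2$.

**Lemma 4.2.** *Let $(x,y_0)$ be positive with $|q_0|<\pi/2$, and put $Q=\pi/2-q_1$. Then one of the following holds.*

(i) *The edge $(x,y_1)$ is positive and $|q_1|<\pi/2$.*

(ii) *We have $0\le\arg y_1<\pi$, $\ P:=p_1>0$, $\ -f<Q<\pi/2$, and $\tan Q\sin2f\le\tanh P\sinh2g$.*

(iii) *We have $P:=-p_1>0$, $\ 0<Q<\pi/2$, and $\tan Q\le\kappa\tanh P$.*

*In case (iii) we have $-\pi<\arg(y_1/x)\le-\pi/2$, and $Q\ge f$ implies $Q/f\le P/g$.*

In case (iii) we say that $y_1$ ***overshoots***.

*Proof.* If $q_1\ge\pi/2$, then (8) for $y_0$ gives $-\kappa\tanh p_0<\tan(Q+f)\le\tan f$. So $p_1>0$ and (ii) holds. Now let $q_1<\pi/2$.

If $\operatorname{Im}y_1\ge0$, then $p_1$ and $q_1$ have the same sign by (9). They are not both negative, since then $\tanh p_0\tan q_0>\tanh p_1\tan q_1$. So (ii) holds.

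If $\operatorname{Im}y_1<0$ and (i) fails, then $p_1q_1<0$ by (8). The case $p_1<0$ is (iii). Suppose that $p_1>0>q_1$. Put $\alpha=q_0+\pi/2$ and $p=\max(p_0,0)$. Then (8) for $y_0$ gives $\tan\alpha>\kappa\tanh p$, and so
$$\tan(\alpha+f)>\tan\alpha+\tan f>\kappa(\tanh p+\tanh g)\ge\kappa\tanh p_1.$$
By (8) this says that $\operatorname{Re}(y_1/x)>0$, a contradiction.

In case (iii), the bound on the argument follows from $y_1/x=-i\sinh(P+iQ)/\sinh w$. If $Q\ge f$, then $P\ge g$, and convexity gives
$$\frac Qf\le\frac{\tan Q}{\tan f}\le\frac{\tanh P}{\tanh g}\le\frac Pg. \qquad ∎$$

When $x$ is small we write $\varepsilon=|\tanh w|=\sinh h$. Then $y_n$ is small if and only if $|\cosh u_n|\le\varepsilon$, and this forces $|p_n|\le h$. Tameness gives $|\cosh u_n|^2>\varepsilon^2/2$ for all $n$. We call an index $n$ ***close*** if $q_n$ is within $f/2$ of $\pi/2+\pi\mathbb Z$.

**Lemma 4.3.** *Let $x$ be small.*

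(a) *If $\cosh\zeta=0$, then no $u_n$ lies in the rectangle $\zeta+[0,g]+i[0,f]$.*

(b) *If $2g\le h$, then $f<\pi/3$ and $\varepsilon^2\le\frac83\sin^2f$.*

(c) *If $n$ is close, then $\sinh|p_n|>\varepsilon/2$, and hence $|p_n|>h/2$.*

(d) *If $n$ is close and $p_n>0$, then no $y_j$ with $j\ge n+2$ is small. If $n$ is close and $p_n<0$, the same holds for $j\le n-2$.*

*Proof.* (a) If $u_n=\zeta+P+iQ$ lies in the rectangle, then
$$|\cosh u_n|^2+|\cosh u_{n-1}|^2=\sinh^2P+\sinh^2(g-P)+\sin^2Q+\sin^2(f-Q)\le|\sinh w|^2.$$
So $|y_n|^2+|y_{n-1}|^2\le|x|^2\le4$, contrary to tameness.

For the remaining parts put $m=|\cosh w|^2\in(\frac12,1]$. Since $\varepsilon^2=1-\cos(2f)/m$ and $m\ge\cos^2f$,
$$\begin{aligned}\tan^2f&\le\varepsilon^2\le2\sin^2f&&\text{if }f\le\pi/4,\\ 2\sin^2f&\le\varepsilon^2\le4\sin^2f-1&&\text{if }f\ge\pi/4.\end{aligned} \tag{10}$$

(b) Suppose $f\ge\pi/3$ and put $c=\cosh g$. Tameness and (4) give $\sin^2f<mc$. As $m=c^2-\sin^2f$, we get $c^3/(1+c)>\frac34$, so $c>\frac76$. Then $4\sinh^2g\,(c-\frac13)>1$, and
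$$\varepsilon^2=\frac{\sinh^2g+\sin^2f}{m}<c\big(1+\tfrac43\sinh^2g\big)<\sinh^22g.$$
This contradicts $2g\le h$. The bound on $\varepsilon$ now follows from (10).

(c) By (10) we have $\sin^2(f/2)\le\varepsilon^2/4$. Hence $\sinh^2p_n>\varepsilon^2/2-\varepsilon^2/4$.

(d) Consecutive close indices differ by at most $K=\lceil\pi/f\rceil$. For some such pair $p$ changes sign, so $Kg>h$ by (c).

Suppose that $p_n>0$ and that $y_{n+D}$ is small with $D\ge2$. Then $Dg<h/2$, so $K>2D$. Hence $Df<\pi/2$ and $f<\pi/4$. The number $q_{n+D}$ therefore exceeds an element of $\pi/2+\pi\mathbb Z$ by an amount in $[3f/2,5\pi/8]$. Thus
$$\cos^2q_{n+D}\ge\sin^2\tfrac{3f}2=\frac{(1+2\cos f)^2}{2(1+\cos f)}\sin^2f\ge\tfrac32\sin^2f\ge\tfrac34\varepsilon^2.$$
Together with $\sinh^2p_{n+D}>\varepsilon^2/4$, this shows that $y_{n+D}$ is not small. The other case follows by reversing the order. ∎

### 4.2. Continuing a Positive Edge

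**Lemma 4.4.** *Let $N\ge2$ and let $(x,y_1),\dots,(x,y_{N-1})$ be positive. Suppose that $\operatorname{Re}(y_0/y_1)>0$ and that $y_0$ or $y_1$ is small. Then $y_N$ does not overshoot.*

*Proof.* Suppose that $u_N=-P+i(\pi/2-Q)$ is as in case (iii). We first show that no $y_j$ with $j\le N-2$ is small. For such $j$ we have $|p_j|>2g$.

If $|x|\ge2$, then $\sin f\le\sinh g$. So $|\cosh u_j|^2>4\sinh^2g\ge2|\sinh w|^2$, and $y_j$ is not small.

If $x$ and $y_j$ are both small, then $g<h/2$. The index $N+l$ with $l=\lfloor Q/f+\frac12\rfloor\ge0$ is close, and $p_{N+l}=lg-P<g$. This is clear for $l\le1$, and for $l\ge2$ it follows from $P/g\ge Q/f$. Lemma 4.3(c) now forces $p_{N+l}<0$, and Lemma 4.3(d) gives a contradiction.

It remains to treat the case where $N=2$ and $y_1$ is small. Put
$$r=y_0/y_1,\qquad r'=y_2/y_1,\qquad b=x/y_1,\qquad\theta=\arg b\in(0,\tfrac\pi2).$$
Then $r+r'=x$ and $rr'=1+b^2$. Let $\varphi=\arg(1+b^2)\in(0,2\theta)$. We have $|\arg r|<\pi/2$ and $\arg(y_2/x)=\varphi-\theta-\arg r\le-\pi/2$. Therefore
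$$\tfrac\pi2-\theta+\varphi\le\arg r<\tfrac\pi2,\qquad-\tfrac\pi2<\arg r'\le\theta-\tfrac\pi2. \tag{11}$$
In particular $\varphi<\theta$, so $|b|<1$. With $X=|x|^2$ and $Y=|y_1|^2$ we thus have $2<X<Y\le4$.

Let $\Pi=|y_0y_2|$, so that $\Pi^2=X^2+Y^2+2XY\cos2\theta$. By (11), the angle between $y_0$ and $y_2$ is at least $\pi-(2\theta-\varphi)$. Also $\Pi\cos(2\theta-\varphi)=X+Y\cos2\theta$. Tameness gives $|y_0|^2+|y_2|^2\le2+\Pi^2/2$. Hence
$$XY=|y_0+y_2|^2\le2+\tfrac12\Pi^2-2X-2Y\cos2\theta.$$
With $t=X-2$ this reads $4Y+2tY\le t^2+Y^2+2tY\cos2\theta$. Since $Y\le4$ and $0<t<Y/2$, we get $1-\cos2\theta<\frac14$, that is, $\sin^2\theta<\frac18$.

Tameness also gives $|y_0|+|y_2|\le\sqrt2+\Pi/\sqrt2\le\sqrt2(1+Y)$. By (11),
$$\operatorname{Re}x\le(|r|+|r'|)\sin\theta<\frac{\sqrt2\,(1+Y)}{\sqrt{8Y}}\le\frac54.$$
But $0<\arg x<\theta$ gives $\operatorname{Re}x>\sqrt2\sqrt{7/8}>\frac54$. ∎

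**Lemma 4.5.** *Let $x$ be small, let $(x,y_0)$ be positive, and let $y_1$ be in case (ii). Then $\operatorname{Re}(y_1/x)>0$. If moreover $\arg y_1-\arg y_0<\pi/2$, then no $y_n$ with $n\ge2$ is small.*

*Proof.* If $Q\le0$, then $P>g$ by Lemma 4.3(a). So $\sin Q+\kappa\tanh P\cos Q>0$ for either sign of $Q$, which is the first assertion.

If $Q<-f/2$, then the index $0$ is close and $p_0>0$, so Lemma 4.3(d) finishes the proof. We assume from now on that $Q\ge-f/2$.

Suppose that $y_n$ is small for some $n\ge3$. Then $P+2g\le h$, and Lemma 4.3(b) gives
$$\tan Q\sin2f\le\sinh P\sinh2g\le\sinh^2\tfrac h2\le\tfrac14\varepsilon^2\le\tfrac23\sin^2f<\tan\tfrac f2\sin2f.$$
So the index $1$ is close, contrary to Lemma 4.3(d).

It remains to consider $y_2=xy_1-y_0$. If $|y_1|<|x|$, then $y_1$ is not real, and the hypotheses still hold after exchanging $x$ and $y_1$. So we may assume $X=|x|^2\le Y=|y_1|^2$, and again $Q\ge-f/2$. Supposing that $y_2$ is small, we show that $|y_2|^2\ge X+Y>4$.

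First let $\arg y_1\le\arg x$. Put $a=\arg x$, $b=\arg y_1$, $c=-\arg y_0$ and $d=a-b\ge0$. Dividing (1) by $xy_0y_1$ and taking imaginary parts gives
$$|y_0|^2\sin(a+b+c)=X\sin(c+d)+Y\sin(c-d).$$
Here $0<c+d\le a+b+c<\pi-(c+d)$, and $\sin(c-d)\le\sin(c+d)\cos2d$. So $|y_0|^2\le X+Y\cos2d$. The claim follows from
$$|y_0y_2|^2=(X+Y\cos2d)(X+Y)+Y(Y-X)(1-\cos2d).$$

Now let $\arg y_1>\arg x$. By (3), $|y_2|^2-X-Y$ is a positive multiple of
$$\sinh P\sinh g\cosh(P+g)-\sin f\sin Q\cos(f-Q).$$
If $Q\ge0$, the assumption on the arguments gives $\tan Q\tan f\le\tanh P\tanh g$, so this expression is nonnegative. If $Q<0$, then $2g<P+g\le h$, so $f<\pi/3$. Then $\cos(f-Q)>0$, and the expression is again nonnegative. ∎

### 4.3. The Positive Path

**Lemma 4.6.** *Suppose that there are infinitely many small vertices. After applying an element of $\Sigma$, there is a positive edge $(x,y)$ with $x$ small such that, starting from $y$ and following positive edges at $x$ in either direction, no neighbor overshoots.*

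*Proof.* Let $M\in[\sqrt2,2]$ be the infimum of the moduli of the values. There is a nonreal small vertex $x$ with $|x|^2<\frac65M^2$. This is clear if $M<2$. If $M=2$, it follows from Lemma 2.3(c), since a vertex with value $\pm2$ has at most one real neighbor.

Using $\Sigma$ we arrange $0<f\le\pi/2$. Number the neighbors so that $p_0\le0<p_1$, and put $c=\cosh g$, $k=\cos f$. Then
$$\tfrac53(c^2-k^2)=\tfrac53|\sinh w|^2<|\cosh u_0|^2+|\cosh u_1|^2\le c^2+k.$$
So $2c^2<5k^2+3k\le2(1+k)^2$. This gives $f<\pi/2$ and $c<1+k$.

Changing the signs of all $y_n$ adds $\pi i$ to $u_n$. So we may assume that the line through the $u_n$ meets the imaginary axis at $iq^*$ with $|q^*|\le\pi/2$. The inequality is strict by Lemma 4.3(a).

We claim that $\operatorname{Re}(y_n/x)>0$ whenever $|q_n|<\pi/2$. This excludes overshooting. If it fails then, up to reversing the order, $u_n=-P+i(\pi/2-Q)$ with $P,Q>0$ and $\tan Q\le\kappa\tanh P$. The inequality $q^*<\pi/2$ says that $P/g<Q/f$. By the last display in the proof of Lemma 4.2 we get $Q<f$, and then $P<g$. Now $u_{n+1}$ contradicts Lemma 4.3(a).

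It remains to find $n$ with $|q_n|<\pi/2$ and $\operatorname{Im}y_n<0$. If $q_0\ge0$ we take $n=0$, and if $q_1\le0$ we take $n=1$. Otherwise $|p_0|+|p_1|=g$ and $|q_0|+|q_1|=f$, so
$$(\tanh p_0\tan q_0)(\tanh p_1\tan q_1)\le\tanh^2\tfrac g2\,\tan^2\tfrac f2.$$
The inequality $\tanh\frac g2\tan\frac f2<\sin2f/\sinh2g$ is equivalent to $c(c-1)<k(1+k)$, which holds. By (9), one of $n=0,1$ works. ∎

**Proposition 4.7.** *A tame map with at least two end invariants has exactly two. After applying an element of $\Sigma$, every edge separating them is positive, with the first vertices of these edges all on the same side.*

*Proof.* The end invariants are irrational, so there are infinitely many small vertices by Lemma 2.3(d). Start at the edge given by Lemma 4.6 and build a path of edges in each of the two directions, as follows. At a positive edge $(L,R)$, stop if neither endpoint is small. Otherwise let $z$ be the third vertex of the next triangle. Continue with $(z,R)$ if $\operatorname{Im}z>0$, continue with $(L,z)$ if $\operatorname{Im}z<0$, and stop if $z$ is real.

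We check that $z$ overshoots neither as a neighbor of $L$ nor, after conjugation, as a neighbor of $R$.

- For the first vertex $x$ of the initial edge, this is Lemma 4.6.
- For the second vertex of the initial edge, let $z'$ be the vertex behind that edge. Then $\operatorname{Re}(z'/x)>0$ by Lemmas 4.2, 4.5 and 4.6. So Lemma 4.4 applies with $(y_0,y_1)=(\bar z',\bar x)$.
- Every other vertex was created from a positive edge with a small endpoint. Lemma 4.4 applies with that edge as $\{y_0,y_1\}$.

By Lemma 4.2 each new edge is positive, and a real $z$ is positive, hence at least $2$.

Let $S$ be the set of all vertices met in the construction. We claim that the small neighbors of a small vertex $v\in S$ lie in $S$. If $v$ is not real, then in each direction the path either stays at $v$ forever or reaches a neighbor in case (ii), and Lemma 4.5 applies. If $v=2$, it has consecutive neighbors in $S$ on opposite sides of the real axis. All its other neighbors then have $|\operatorname{Im}y_n|>2$.

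By Lemma 2.3(c), all small vertices lie in $S$. By Lemma 2.3(d), every end invariant is a limit of the path. So the path is infinite in both directions and joins the only two end invariants. ∎

## 5. The Ending Lamination Theorem

### 5.1. Rigidity

**Proposition 5.1.** *Two tame maps $\phi,\phi'$ with the same two end invariants are equivalent.*

*Proof.* Let $e_k=(L_k,R_k)$, $k\in\mathbb Z$, be the consecutive edges separating the end invariants, with $L_k$ on the left. By Proposition 4.7 we may assume that they are positive for both maps. For a vertex $v$ of these edges put $\delta v=\log\phi'(v)-\log\phi(v)$. The numbers
$$\xi_k=\log\frac{\phi(L_k)}{\phi(R_k)},\qquad\xi_k'=\log\frac{\phi'(L_k)}{\phi'(R_k)}$$
lie in the strip $0<\operatorname{Im}\xi<\pi/2$. Put $\Delta_k=\xi_k'-\xi_k=\delta L_k-\delta R_k$.

Let $z_k^+$ and $z_k^-$ be the third vertices of the triangles after and before $e_k$. With $\omega(a,b)=\operatorname{Im}(\bar ab)$, define
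$$B_k=\omega(\delta R_k-\delta L_k,\ \delta z_k^+-\delta L_k).$$
This is twice the signed area of the Euclidean triangle $(\delta L_k,\delta R_k,\delta z_k^+)$. Hence
$$B_k=\pm\omega(\Delta_k,\Delta_{k+1}),\qquad B_{k-1}=-\omega(\delta R_k-\delta L_k,\ \delta z_k^--\delta L_k).$$
By (2) we have $z_k^+z_k^-=L_kR_k\cdot2\cosh\xi_k$. This identity also holds for principal logarithms, since the imaginary parts of the two sides differ by less than $2\pi$. Therefore
$$B_{k-1}-B_k=\omega\big(\Delta_k,\ \log\cosh\xi'_k-\log\cosh\xi_k\big)=|\Delta_k|^2\int_0^1\operatorname{Im}\tanh(\xi_k+t\Delta_k)\,dt. \tag{12}$$
On the strip,
$$\operatorname{Im}\tanh(a+i\theta)=\frac{\sin2\theta}{\cosh2a+\cos2\theta}>0.$$
So $B_k$ is nonincreasing, and $B_{k-1}=B_k$ only if $\Delta_k=0$.

Call $k$ a hinge if $e_{k-1}$ and $e_{k+1}$ have no common vertex. As the end invariants are irrational, there are infinitely many hinges in both directions. For either map, every $e_k$ has a small endpoint by Lemma 2.3(b). At a hinge, an endpoint of $e_k$ which is not small therefore lies in a triangle with two small vertices. By (2) and tameness, the values of both maps on $e_k$ and $e_{k+1}$ have modulus between $\sqrt2$ and $60$.

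So $B_k$ is bounded along the hinges. Being monotone it is bounded, and (12) tends to $0$ as $k\to\pm\infty$. If $k$ is a hinge and $j\in\{k,k+1\}$, the real parts of $\xi_j,\xi_j'$ are bounded. The right side of (12) at $j$ is then at least a fixed positive multiple of $|\operatorname{Im}\Delta_j|^3$. Thus $\operatorname{Im}\Delta_k$ and $\operatorname{Im}\Delta_{k+1}$ tend to $0$ along the hinges, while the real parts stay bounded.

It follows that $B_k\to0$ along the hinges in both directions. By monotonicity all $B_k$ vanish, and hence so do all $\Delta_k$. The two maps are then proportional on a triangle, and by (1) the factor is $1$. ∎

**Theorem 5.2.** *Let $\phi,\phi'$ be Markov maps with $\mathcal E(\phi)=\mathcal E(\phi')$. If this set has at least two points and contains no point of $\mathbb Q\cup\{\infty\}$, then $\phi$ and $\phi'$ are equivalent.*

*Proof.* By Lemma 2.3(a) and Corollary 2.6, each map is tame or wild. If one is wild, apply Theorem 3.5. Otherwise apply Propositions 4.7 and 5.1. ∎

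### 5.2. Comparison with Kleinian Groups

We use two classical results. Jørgensen's inequality [Jor1] says that
$$|\operatorname{tr}^2K-4|+|\operatorname{tr}[K,M]-2|\ge1$$
if $K$ and $M$ generate a discrete nonelementary group. Thurston's double limit theorem [Thu] implies that any two distinct irrational slopes are end invariants of some discrete faithful representation with commutator trace $-2$; see [Min].

**Theorem 5.3.** *Let $\rho$ be a representation whose Markov map has at least two end invariants, all irrational. Then exactly one of the following holds.*

(a) *There are exactly two end invariants, and $\rho$ is discrete and faithful.*

(b) *The set of end invariants contains a Cantor set, and $\rho$ is not discrete.*

*Proof.* Let $M,N$ be the images of a pair of generators, and put $x=\operatorname{tr}M$ and $K=[M,N]$. Then $\operatorname{tr}(M^{-1}K)=x$, so Fricke's identity gives $\operatorname{tr}[K,M]=2+4x^2$. If $x\neq0$, then $K$ is parabolic and $M$ moves its fixed point, so they generate a nonelementary group. For a discrete representation we conclude that $x=0$ or $|x|\ge\frac12$. Hence a wild map is not discrete, and Lemma 2.7 gives (b).

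If the map is tame, it has exactly two end invariants. Let $\rho_0$ be a discrete faithful representation having these as end invariants. It has no elliptic vertex and is not wild, so it is tame. By Propositions 4.7 and 5.1 it is equivalent to $\rho$. ∎

**Remark 5.4.** Applied to two discrete faithful representations, the same argument recovers the doubly degenerate case of Minsky's theorem. A positive edge $(L,R)$ corresponds to an ideal tetrahedron whose cusp triangle has sides $L^2$, $R^2$ and $L^2+R^2$. These are the tetrahedra of [Gue], and the sign in (12) expresses the concavity of their volume in the dihedral angles.

## 6. Examples

We first show that rational end invariants cannot be allowed in Theorem 5.2.

**Example 6.1.** For $f=\pi/15$ and $f=2\pi/15$, take a Markov map with $x=y_0=2\cos f$ on a fixed edge. By (1), the neighbors of $x$ are $y_j=y_0\cos jf+b\sin jf$ with $b^2=-(y_0^2+4\cot^2f)$. Thus
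$$|y_j|^2=4\cos^2f\left(1+\frac{\sin^2jf}{\sin^2f}\right).$$
If $15\mid j$, then $y_j=\pm2\cos f$. Otherwise $|\sin jf|>\frac12\sin f$, so $|y_j|^2>5\cos^2f>4$.

The same computation applies at both ends of every edge with values $\pm2\cos f$. By Lemma 2.3(c), the small vertices are those reached from the initial edge by repeatedly taking every fifteenth neighbor. This set does not depend on $f$, and all its members are elliptic. By Lemma 2.3, its closure is the set of end invariants of both maps. The closure is infinite, and it is not the whole circle because the edge $(y_1,y_2)$ has no small endpoint. The two maps are not equivalent, since $|x|$ differs.

The second example shows that in Theorem 5.3(b) the set of end invariants need not itself be a Cantor set.

**Example 6.2.** The automorphism $F(x,y,z)=(y,z,yz-x)$ moves along a sequence of triangles $(P_j,P_{j+1},P_{j+2})$ converging to an irrational point $\lambda$. Let $\alpha=(3+i\sqrt3)/2$. The solution $(\alpha,\bar\alpha,\alpha)$ of (1) is fixed by $F^2$. The derivative of $F^2$ on $\mathbb C^3$ has trace $6$ and determinant $1$ there, and $F$ preserves $x^2+y^2+z^2-xyz$. So the eigenvalues along the surface are $(5\pm\sqrt{21})/2$. The stable manifold of this saddle is the image of an injective holomorphic map from $\mathbb C$.

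The vertex $P_j$ has consecutive neighbors $(y_0,\dots,y_3)=(P_{j-2},P_{j-1},P_{j+1},P_{j+2})$. At the fixed point we have $y_1=y_2$, so $p_n=(n-\frac32)g$. Here $\cosh2g=(3+\sqrt{13})/4$ and $|\coth w|^2=3/\sqrt{13}$. Thus every other neighbor satisfies
$$|y_n|\ge2|\coth w|\sinh(5g/2)>3.$$
So at the fixed point the $P_j$ are the only small vertices, and no vertex is elliptic.

At any point of the stable manifold, continuity shows that for large $j$ these other neighbors of $P_j$ are still not small. By Lemma 2.3(c), the only small vertices near $\lambda$ are then the $P_j$. Their values are bounded, so $\lambda$ is an end invariant, and it is isolated by Lemma 2.3(d).

The value at each vertex is an entire function on the stable manifold. Some coordinate is nonconstant, so it has modulus less than $1$ on a nonempty open set. The constant functions are not elliptic, and each nonconstant one is real only on a nowhere dense closed set. By Baire's theorem the open set contains a map without elliptic vertices. This map is wild. Its set of end invariants contains both a Cantor set and the isolated point $\lambda$, so the dendrite conjecture fails.
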